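# An equivariant quantum Littlewood–Richardson rule for all cominuscule varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a manifestly positive, root-system uniform rule for all Schubert structure constants of the torus-equivariant quantum cohomology of a cominuscule flag variety. In particular, this solves the equivariant and the quantum Littlewood–Richardson problems for Lagrangian and maximal orthogonal Grassmannians. The rule counts paths in an explicit graph whose vertices are generalized clans.

## 1. Introduction

Let $X=G/P$ be cominuscule. Thus $X$ is a Grassmannian, a Lagrangian Grassmannian $LG(n,2n)$, a maximal orthogonal Grassmannian $OG(n,2n)$, a quadric, the Cayley plane or the Freudenthal variety. In its equivariant quantum cohomology write
$$\sigma^\lambda\star\sigma^\mu=\sum_{\nu,d}N_{\lambda\mu}^{\nu,d}\,q^d\sigma^\nu .$$
Graham [Gr], for $d=0$, and Mihalcea [M1], in general, proved that $N_{\lambda\mu}^{\nu,d}$ is a polynomial in the simple roots with nonnegative coefficients. The Littlewood–Richardson problem asks for a combinatorial rule that exhibits this positivity.

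**Previous results.**

* For Grassmannians of type A, Knutson and Tao [KnT] gave a positive equivariant rule. Quantum rules follow from [BKT] and the two-step flag rules of [Co, BKPT]. Buch [Bu], using [BM], gave an equivariant quantum rule.
* For ordinary cohomology, Stembridge's rule [St] covers $LG$ and $OG$, by Pragacz [Pr]. Thomas and Yong [TY] gave a uniform rule for all cominuscule $X$.
* Beyond ordinary cohomology, the results for $LG$ and $OG$ are partial. They include quantum Pieri rules and formulas in special degrees [KrT], equivariant Pieri rules [LiR], localization formulas [IN], and an algorithm that uses subtraction and division [M2]. The "quantum equals classical" theorems [BKT, CMP, BM] transfer the problem to submaximal isotropic Grassmannians, but do not give a positive rule there.

Robichaux, Yadav and Yong [RYY] single out the "still unsolved problem of finding a combinatorial rule for equivariant Schubert calculus of maximal orthogonal and Lagrangian Grassmannians". They conjecture a rule for a specialization of it; see also [Ro, Problem 1.2]. To my knowledge, both this problem and the non-equivariant quantum problem for $LG$ and $OG$ have remained open.

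**What is new.** Theorem 1 expresses every $N_{\lambda\mu}^{\nu,d}$, for every cominuscule $X$, as a sum over explicit paths. Each path contributes a product of distinct positive roots. This solves both problems and their common generalization. The rule is also a combinatorial interpretation in the formal sense of membership in $\#\mathsf P$ (Corollary 3). We do not treat $K$-theory or the particular tableau conjecture of [RYY].

**The idea.** Wyser [Wy] observed that certain Richardson varieties are orbit closures of a spherical subgroup $K$, namely those indexed by $(1,2,1,2)$-avoiding clans. Their classes can then be computed from the weak order by Brion's theorem [Br].

In Wyser's examples, $G/K$ is the open $G$-orbit in a product of two cominuscule varieties. His Richardson varieties correspond to products of Schubert varieties. A Borel subgroup has finitely many orbits on the whole product [Li]. Hence diagonal Schubert varieties, Gromov–Witten cycles and the components of their Borel-stable degenerations are orbit closures too. We degenerate an arbitrary orbit closure, one root at a time, into products of Schubert varieties, and we use the weak order to compute each step.

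Degeneration by root subgroups is the method of [FMSS, Gr]. Our recursion resembles Lascoux–Schützenberger transition [LS] and the geometric rules of Vakil [Va] and Coskun [Co]. The description of orbits by orthogonal sets of roots follows Panyushev [Pa] and Gandini–Maffei [GM]. For the weak order see [RS, AP], and for the related "preclans" in type A see [CFXY]. We prove all the facts about orbits that we use.

## 2. The rule

### 2.1 Notation

Let $G$ be a simple, simply connected complex group, with maximal torus and Borel subgroup $T\subset B$. Let $\Phi\supset\Phi^+$ be the roots and positive roots, $W$ the Weyl group, and $(\ ,\ )$ an invariant inner product. Choose root vectors $e_\alpha$, and put $u_\alpha(t)=\exp(te_\alpha)$ and $U_\alpha=u_\alpha(\mathbb C)$. Fix a total order $\prec$ on $\Phi^+$ along which height weakly increases.

A nonzero coweight $\lambda$ is *minuscule* if $\lambda(\Phi)\subset\{-1,0,1\}$. A $W$-orbit $\Lambda$ of minuscule coweights determines a cominuscule variety $X$, and every cominuscule variety arises this way. The $T$-fixed points are $x_\lambda$ for $\lambda\in\Lambda$. The stabilizer of $x_\lambda$ has Lie algebra $\mathfrak p_\lambda=\mathfrak t\oplus\bigoplus_{\lambda(\alpha)\le0}\mathfrak g_\alpha$. The antidominant element $\lambda_0\in\Lambda$ gives the $B$-fixed point. Put
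$$I(\lambda)=\{\alpha\in\Phi^+:\lambda(\alpha)=1\},\qquad \ell(\lambda)=|I(\lambda)|.$$

The Schubert variety $X_\lambda=\overline{Bx_\lambda}$ has dimension $\ell(\lambda)$. The classes $\sigma^\lambda=[\overline{B^-x_\lambda}]$ are dual to the classes $[X_\lambda]$. We identify a character $\chi$ with the equivariant class of the origin in $\mathbb C_\chi$. By definition,
$$N_{\lambda\mu}^{\nu,d}=\int_{\overline M_{0,3}(X,d)}\mathrm{ev}_1^*\sigma^\lambda\cdot\mathrm{ev}_2^*\sigma^\mu\cdot\mathrm{ev}_3^*[X_\nu].$$

We allow a second orbit $\Lambda'$, with variety $X'$. For Theorem 1, take $\Lambda'=\Lambda$.

### 2.2 Clans and three operations

A **clan** is a triple $c=(\lambda,\mu,S)$, where $\lambda\in\Lambda$, $\mu\in\Lambda'$, and $S$ is a set of pairwise orthogonal roots in $J=I(\lambda)\cap I(\mu)$. Its **diagram** is
$$D(c)=\{\delta\in J:\ \delta-\gamma\notin\Phi^+\cup\{0\}\text{ for all }\gamma\in S\}.$$
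We call $c$ **terminal** if $D(c)=\varnothing$. The *type* of a root $\alpha$ is $(\lambda(\alpha),\mu(\alpha))$. For a simple root $\alpha\notin S$, put $s_\alpha c=(s_\alpha\lambda,s_\alpha\mu,s_\alpha S)$.

The proofs will show that the following operations are well defined.

**Raising.** For a simple root $\alpha$, define $\partial_\alpha c$ as follows, and extend linearly.

1. If $(\lambda+\mu)(\alpha)>0$, then $\partial_\alpha c=0$.
2. If $(\lambda+\mu)(\alpha)<0$, then $\partial_\alpha c=s_\alpha c$.
3. In type $(-1,1)$, $\partial_\alpha c=(s_\alpha\lambda,\mu,S\cup\{\alpha\})$. In type $(1,-1)$, $\partial_\alpha c=(\lambda,s_\alpha\mu,S\cup\{\alpha\})$.
4. In type $(0,0)$, $\partial_\alpha c=0$ unless $\gamma-\alpha\in D(c)$ for some, necessarily unique, $\gamma\in S$. In that case
$$\partial_\alpha c=\begin{cases}s_\alpha c&\text{if }(\gamma,\alpha)\ne0,\\ 2\,\big(\lambda,\mu,(S\setminus\{\gamma\})\cup\{\gamma+\alpha,\gamma-\alpha\}\big)&\text{if }(\gamma,\alpha)=0.\end{cases}$$

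**Poles.** Let $\beta\in S$. Let $\alpha$ be the first simple root with $(\lambda+\mu)(\alpha)>0$; one exists because $(\lambda+\mu)(\beta)=2$. Put $c'=s_\alpha c$ if $\alpha\notin S$, and $c'=(s_\alpha\lambda,\mu,S\setminus\{\alpha\})$ if $\alpha\in S$. Define
$$\Pi(c,\beta)=\begin{cases}(s_\alpha\lambda,\mu,S\setminus\{\alpha\})+(\lambda,s_\alpha\mu,S\setminus\{\alpha\})&\text{if }\alpha=\beta,\\ \langle\beta,\alpha^\vee\rangle\,c'+\partial_\alpha\Pi(c',s_\alpha\beta)&\text{if }\alpha\ne\beta.\end{cases}$$
The recursion stops because $\ell(\lambda)+\ell(\mu)$ decreases. We have $\langle\beta,\alpha^\vee\rangle\in\{0,1,2\}$ by (R1) below. So $\Pi(c,\beta)$ is a sum of at most $\ell(\lambda)+\ell(\mu)+1$ terms, each a clan times a power of $2$.

**Pivoting.** Suppose $c$ is not terminal, and let $\beta=\beta(c)$ be the $\prec$-largest element of $D(c)$. Put
$$S_\beta=\{\gamma\in S:(\gamma,\beta)\neq0\},\qquad p=\sum_{\gamma\in S_\beta}\langle\beta,\gamma^\vee\rangle\in\{0,1,2\}.$$
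Define $c^\sharp=(\lambda,\mu,S^\sharp)$ by
$$S^\sharp=\begin{cases}(S\setminus S_\beta)\cup\{\beta\}&\text{if }p\le1,\\ (S\setminus S_\beta)\cup\{\beta,\beta'\}&\text{if }p=2,\end{cases}\qquad\text{where }\ \beta'^\vee=\sum_{\gamma\in S_\beta}\gamma^\vee-\beta^\vee .$$

### 2.3 The graph and the theorems

The **transition graph** has the clans as vertices. A terminal clan has no outgoing edges. A nonterminal clan $c$, with $\beta=\beta(c)$, has the following outgoing edges:

* one edge $c\to c^\sharp$ of weight $\beta$;
* $m$ edges $c\to c''$ of weight $1$, whenever $c''$ has coefficient $m$ in $\Pi(c^\sharp,\beta)$.

The weight of a path is the product of its edge weights. Let $\mathcal P(c;\lambda,\mu)$ be the sum of the weights of all paths from $c$ to a terminal clan whose first two entries are $\lambda,\mu$. Extend $\mathcal P$ linearly in $c$.

It remains to specify the starting vertex. Let $R=\{\alpha:\lambda_0(\alpha)=-1\}\subset\Phi^+$. Choose $\theta_1,\dots,\theta_r$ successively, for as long as possible, with $\theta_i$ of maximal height among the roots of $R$ orthogonal to $\theta_1,\dots,\theta_{i-1}$. This is the usual cascade. Its roots are long: in standard coordinates they are the $2y_i$ in type C, and $y_1\pm y_2$ in type B. With $\iota$ the Fano index, the standard numerical data are:

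| $X$ | $Gr(k,n)$, $k\le n/2$ | $LG(n,2n)$ | $OG(n,2n)$ | $Q^n$ | $E_6/P_6$ | $E_7/P_7$ |
|---|---|---|---|---|---|---|
| $\dim X$ | $k(n-k)$ | $n(n+1)/2$ | $n(n-1)/2$ | $n$ | 16 | 27 |
| $\iota$ | $n$ | $n+1$ | $2n-2$ | $n$ | 12 | 18 |
| $r$ | $k$ | $n$ | $\lfloor n/2\rfloor$ | 2 | 2 | 3 |

For $0\le d\le r$, put $\lambda_d=\lambda_0+\theta_1^\vee+\dots+\theta_d^\vee$. Write $\nu=s_{\alpha_1}\cdots s_{\alpha_l}\lambda_0$ with the $\alpha_i$ simple and $l=\ell(\nu)$. Set
$$c(\nu,d)=\partial_{\alpha_1}\cdots\partial_{\alpha_l}\big(\lambda_d,\lambda_d,\{\theta_1,\dots,\theta_d\}\big).$$
This is zero or a positive multiple of one clan. In particular, $c(\nu,0)=(\nu,\nu,\varnothing)$.

> **Theorem 1.** For every cominuscule $X$ and all $\lambda,\mu,\nu\in\Lambda$,
> $$N_{\lambda\mu}^{\nu,d}=\mathcal P\big(c(\nu,d);\lambda,\mu\big)\qquad(0\le d\le r),$$
> and $N_{\lambda\mu}^{\nu,d}=0$ for $d>r$. Every path has at most $|\Phi^+|$ edges, and its weight is a product of distinct positive roots.

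The main step is a formula for orbit closures. For $c=(\lambda,\mu,S)$, put
$$e=\sum_{\gamma\in S}e_\gamma,\qquad z_c=(x_\lambda,\exp(e)x_\mu),\qquad Y_c=\overline{Bz_c}\subset X\times X',$$
where $B$ acts diagonally. Since $S$ is linearly independent, rescaling the $e_\gamma$ moves $z_c$ within its $T$-orbit. We extend $c\mapsto[Y_c]$ linearly.

> **Theorem 2.** If $c=(\lambda,\mu,S)$ is terminal, then $Y_c=X_\lambda\times X'_\mu$. Otherwise, with $\beta=\beta(c)$,
> $$[Y_c]=\beta\,[Y_{c^\sharp}]+[Y_{\Pi(c^\sharp,\beta)}]\quad\text{in }H_T^*(X\times X'),$$
> and every clan on the right has its diagram contained in $\{\delta:\delta\prec\beta\}$. Consequently, for every clan $c$,
> $$[Y_c]=\sum_{\lambda',\mu'}\mathcal P(c;\lambda',\mu')\,[X_{\lambda'}\times X'_{\mu'}].$$

> **Corollary 3.**
> (a) With the rank given in unary, the coefficient of a given monomial in the simple roots in $N_{\lambda\mu}^{\nu,d}$ is a $\#\mathsf P$ function. In particular, so are the three-point genus-zero Gromov–Witten invariants of $LG$ and $OG$.
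>
> (b) Let $X=G/P$ and $X'=G/Q$ be cominuscule, with $P,Q\supset B$ and antidominant coweights $\lambda_0,\mu_0$. For $w\in W^{P\cap Q}$, the coefficient of $\sigma^w$ in the product of the pullbacks of $\sigma^\lambda$ and $\sigma^\mu$ to $H_T^*(G/(P\cap Q))$ is $\mathcal P((w\lambda_0,w\mu_0,\varnothing);\lambda,\mu)$.

The rule also covers $OG(n,2n+1)\cong OG(n+1,2n+2)$ with its type B torus, because positive roots of $D_{n+1}$ restrict to positive roots of $B_n$.

### 2.4 The Lagrangian case

Here $\Lambda=\{\pm\frac12\}^n$. The strict partition of $\lambda$ has a part $n+1-i$ for each $i$ with $\lambda_i>0$. Extend $\lambda$ and $\mu$ to length $2n$ by $\lambda_{2n+1-i}=-\lambda_i$. In position $i$, write

* an opening bracket if $\lambda_i=\mu_i>0$;
* a closing bracket if $\lambda_i=\mu_i<0$;
* the sign of $\lambda_i-\mu_i$ otherwise.

A root of $J$ is an arc from an opening bracket to a later closing bracket, taken together with its mirror image. So $S$ is a mirror-symmetric partial matching of the brackets. Such an arc $(i,j)$ lies in $D(c)$ when neither endpoint has a partner in $[i,j]$.

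The clans with all brackets matched are the skew-symmetric clans of [Wy]. On them, the $\partial_\alpha$ are Wyser's weak order moves, and the factor $2$ is his double edge. Such a clan is terminal exactly when it avoids $(1,2,1,2)$.

**Example.** For $LG(2,4)$, the positive roots are $\alpha_1,\alpha_2$, $\eta=\alpha_1+\alpha_2$ and $\theta=2\alpha_1+\alpha_2$. Label the elements of $\Lambda$ by their lengths $0,1,2,3$. Write $\langle ij\rangle$ for the terminal clan with first entries $i,j$. Some transitions are:
$$\begin{aligned}
(2,2,\varnothing)&\to\theta\,(2,2,\{\theta\})+2\langle11\rangle+\langle02\rangle+\langle20\rangle,\\
(3,3,\varnothing)&\to\theta\,(3,3,\{\theta\})+(1,3,\varnothing)+(3,1,\varnothing),\\
(2,2,\{\theta\})&\to\alpha_1\langle22\rangle+\langle12\rangle+\langle21\rangle,\\
(3,3,\{\theta\})&\to\eta\,(3,3,\{\eta\})+\langle22\rangle+\langle13\rangle+\langle31\rangle,\\
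(3,3,\{\eta\})&\to\alpha_2\langle33\rangle+\langle23\rangle+\langle32\rangle,\\
(1,3,\varnothing)&\to\alpha_2\langle13\rangle+\langle03\rangle+\langle12\rangle.
\end{aligned}$$
The first four clans on the left are $c(2,0)$, $c(3,0)$, $c(0,1)$ and $c(1,1)$. Counting paths to $\langle22\rangle$ gives
$$\sigma^2\star\sigma^2=\alpha_1\theta\,\sigma^2+\theta\,\sigma^3+\alpha_1q+q\,\sigma^1,$$
in agreement with the equivariant quantum Chevalley formula.

## 3. Roots and tangent spaces

Type $G_2$ has no minuscule coweight. Hence:

**(R0)** Squared root lengths differ by a factor of at most $2$. The sum of two roots with positive inner product is not a root.

Let $\lambda$ be minuscule, and let $S$ be an orthogonal set of roots on which $\lambda=1$.

**(R1)** If $\gamma,\delta$ are roots with $\lambda(\gamma)=\lambda(\delta)=1$, then $\gamma+\delta\notin\Phi$. Hence $(\gamma,\delta)\ge0$.

**(R2)** If $\varepsilon$ is a root with $\lambda(\varepsilon)=0$, then $\gamma+\varepsilon\in\Phi$ for at most one $\gamma\in S$.

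To prove (R2), suppose that $\gamma\ne\gamma'$ both qualify. By (R1), $(\varepsilon,\gamma')=(\gamma+\varepsilon,\gamma')\ge0$, so $(\varepsilon,\gamma')=0$ by (R0). Likewise $(\varepsilon,\gamma)=0$. Then $\gamma'-\varepsilon=s_\varepsilon(\gamma'+\varepsilon)$ is a root and $(\gamma+\varepsilon,\gamma'-\varepsilon)<0$. This contradicts (R1).

Now fix a clan $c=(\lambda,\mu,S)$ and put $z=z_c$. Translation by $(1,\exp(-e))$ identifies $T_z(X\times X')$ with $\mathfrak g/\mathfrak p_\lambda\oplus\mathfrak g/\mathfrak p_\mu$. An element $(\xi,\xi')\in\mathfrak g\oplus\mathfrak g$ then gives the tangent vector $(\xi,\exp(-\operatorname{ad}e)\xi')$. Write $\xi z$ for the vector given by $(\xi,\xi)$.

Types define a bigrading of $\mathfrak g$, in which $e$ has type $(1,1)$. For $\xi$ of type $(a,b)$,
$$\begin{aligned}
\xi z&=(\xi,\xi)&&\text{if }a=1\text{ or }b=1,\\
\xi z&=(0,-[e,\xi])&&\text{if }a=b=0,\\
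\xi z&\in\mathbb C\cdot[e,\xi]z&&\text{if }a+b<0.
\end{aligned}\tag{1}$$
In the last line the scalar is $-1$, $0$, $-\frac12$ for the types $(-1,0)$, $(0,-1)$, $(-1,-1)$ respectively.

**Lemma 4.** We have $\dim Y_c=\ell(\lambda)+\ell(\mu)-|D(c)|$. For $\delta\in I(\mu)$, the vector $(0,e_\delta)$ lies in $\mathfrak bz$ if and only if $\delta\notin D(c)$.

*Proof.* By (1), $\mathfrak bz$ is spanned by the vectors in the first two lines of (1), with $\xi\in\mathfrak b$. The first line gives $(e_\delta,e_\delta)$ for $\delta\in I(\lambda)\cup I(\mu)$.

In the second line, $\mathfrak t$ gives the span of the $(0,e_\gamma)$ with $\gamma\in S$. By (R2), a positive root $\varepsilon$ of type $(0,0)$ gives a nonzero multiple of $(0,e_{\gamma+\varepsilon})$ if $\gamma+\varepsilon\in\Phi$ for some $\gamma\in S$, and gives zero otherwise. So the second line gives exactly the span of the $(0,e_\delta)$ with $\delta\in J\setminus D(c)$.

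The listed vectors are linearly independent, and both claims follow. ∎

For a final segment $A$ of $(\Phi^+,\prec)$, the group $N_A=\prod_{\delta\in A}U_\delta$ is normal in $B$.

**Lemma 5.** $Y_c$ is stable under $1\times N_A$ if and only if $D(c)\cap A=\varnothing$.

*Proof.* The product of $1\times N_A$ with the diagonal $B$ is a connected group. It preserves $Y_c$ exactly when its orbit through $z$ has tangent space $\mathfrak bz$. Since $\exp(-\operatorname{ad}e)$ preserves $\operatorname{Lie}N_A$, the factor $1\times N_A$ contributes the span of the $(0,e_\delta)$ with $\delta\in A\cap I(\mu)$. Apply Lemma 4. ∎

## 4. The weak order

Let $\alpha$ be simple. Let $P_\alpha\supset B$ be its minimal parabolic subgroup, $G_\alpha$ its root $SL_2$, and $\dot s_\alpha\in G_\alpha$ a lift of $s_\alpha$. For a $B$-stable closed subvariety $V$ of a projective $G$-variety, let $\partial_\alpha[V]$ be the pushforward of the cycle $[P_\alpha\times^BV]$ under the action map. This is zero if $V$ is $P_\alpha$-stable. The operation commutes with $G$-equivariant proper pushforward.

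**Lemma 6.** $\partial_\alpha[Y_c]=[Y_{\partial_\alpha c}]$ as cycles.

*Proof.* The variety $Y_c$ is $P_\alpha$-stable exactly when $e_{-\alpha}z\in\mathfrak bz$. Let $H$ be the stabilizer of $z$ in $P_\alpha$. If $Y_c$ is not stable, then $P_\alpha\times^BY_c\to\overline{P_\alpha z}$ is generically finite of degree $[H:H\cap B]$. This degree is the size of the $H$-orbit of the base point of $P_\alpha/B\cong\mathbb P^1$.

The Bruhat decomposition gives the following fact, and its analogue for $\mu$:
$$\text{if }\lambda(\alpha)=-1,\text{ the stabilizer of }x_\lambda\text{ in }P_\alpha\text{ lies in }B.\tag{2}$$
We follow the four cases of the definition.

*Case 1.* By (1), $e_{-\alpha}z\in\mathbb C[e,e_{-\alpha}]z$. Since $\alpha$ is simple, $[e,e_{-\alpha}]\in\mathfrak b$. So $Y_c$ is stable.

*Case 2.* The degree is one by (2). We have $\dot s_\alpha z\in Tz_{s_\alpha c}$, and $Y_{s_\alpha c}$ is stable by Case 1. Hence $\overline{P_\alpha z}=Y_{s_\alpha c}$.

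*Case 3.* The degree is again one. For $\gamma\in S$, neither of $\gamma\pm\alpha$ is a root, because $\lambda$ or $\mu$ takes the value $2$ on it. So $\alpha\perp S$, the triple $\partial_\alpha c$ is a clan, and $G_\alpha$ commutes with $\exp(e)$.

Identify the curves $G_\alpha x_\lambda$ and $\exp(e)G_\alpha x_\mu$ equivariantly with $\mathbb P^1$. Both $z$ and $z_{\partial_\alpha c}$ become pairs of distinct points, so $z_{\partial_\alpha c}\in G_\alpha z$. Finally, $Y_{\partial_\alpha c}$ is stable by Case 1.

*Case 4.* By (1), (R2) and Lemma 4, $Y_c$ fails to be stable exactly when $\gamma-\alpha\in D(c)$ for some $\gamma\in S$. Assume this. Then $\gamma$ is unique by (R2), and $(\gamma,\alpha)\ge0$ by (R0).

Suppose first that $(\gamma,\alpha)>0$. We claim that $\operatorname{Lie}H$ contains $e_\alpha+\xi$ for some $\xi$ in the nilradical of $\operatorname{Lie}P_\alpha$. If no $\gamma'\in S$ has $\gamma'+\alpha\in\Phi$, take $\xi=0$.

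Otherwise take such a $\gamma'$. By (R0), $\gamma'\ne\gamma$. By (R2), $\gamma'-\alpha\notin\Phi$, so $(\gamma',\alpha)<0$. Then $(\gamma',\gamma-\alpha)>0$, so $\varepsilon=\gamma'-(\gamma-\alpha)$ is a root. It is positive because $\gamma-\alpha\in D(c)$, and it differs from $\alpha$. By (1), both $e_\alpha z$ and $e_\varepsilon z$ are nonzero multiples of $(0,e_{\gamma'+\alpha})$. This proves the claim.

Thus the image of $H$ in $\operatorname{Aut}(\mathbb P^1)$ contains $U_\alpha$. The base point has a finite $H$-orbit, so it is fixed, and its complement is a single $H$-orbit. Hence the degree is one and $B\dot s_\alpha z$ is open in $P_\alpha z$, as required.

Suppose now that $(\gamma,\alpha)=0$. Then $\gamma,\alpha$ are short, and $\gamma\pm\alpha$ are orthogonal long roots in $J$. By (R2), $G_\alpha$ fixes $e_{\gamma'}$ for all other $\gamma'\in S$. So
$$\tilde c=\big(\lambda,\mu,(S\setminus\{\gamma\})\cup\{\gamma\pm\alpha\}\big)$$
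is a clan. The group $G_\alpha$ fixes $x_\lambda$ and $x_\mu$, and acts on $\mathfrak g_{\gamma-\alpha}\oplus\mathfrak g_\gamma\oplus\mathfrak g_{\gamma+\alpha}$ as on binary quadratic forms. Diagonalizing the nondegenerate form $e_\gamma$ shows that $z_{\tilde c}\in P_\alpha z$. Since $\gamma\notin D(\tilde c)$, the variety $Y_{\tilde c}$ is stable. So it equals $\overline{P_\alpha z}$.

Finally, $H$ contains $\alpha^\vee(\mathbb C^*)$ and an element of $T\dot s_\alpha$. The finite orbit of the base point therefore consists of the two $T$-fixed points, and the degree is two. ∎

## 5. Poles of semi-invariant functions

Let $f$ be a nonzero rational function on a projective variety $Y$. Let $\operatorname{Pol}(f)$ be the pushforward to $Y$ of the polar divisor of $f$ on the normalization of $Y$. This cycle is compatible with proper birational pushforward. If $f$ is a nonconstant morphism to $\mathbb P^1$, it equals $[f^{-1}(\infty)]$. We never assume that $Y_c$ is normal.

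**Proposition 7.** Let $\beta\in S$. There is a nonzero rational function $f$ on $Y_c$ such that $f(by)=\beta(b)f(y)$ for all $b\in B$, and
$$\operatorname{Pol}(f)=[Y_{\Pi(c,\beta)}].$$

*Proof.* We induct on $\ell(\lambda)+\ell(\mu)$. Let $\alpha$ and $c'$ be as in the definition of $\Pi$. Then $\partial_\alpha c'=c$. By Lemma 6, $Y_c$ is $P_\alpha$-stable and
$$\pi:P_\alpha\times^BY_{c'}\to Y_c$$
is birational.

*Suppose $\alpha=\beta$.* Choose the coordinate on $P_\alpha/B=\mathbb P^1$ in which $u_\alpha(t)\dot s_\alpha B$ is the point $t$. Apply (2) to $s_\alpha\lambda$ and $s_\alpha\mu$. This gives $P_\alpha$-equivariant maps $P_\alpha x_\lambda\to\mathbb P^1$ and $P_\alpha x_\mu\to\mathbb P^1$ sending $x_\lambda$ and $x_\mu$ to $0$. They induce
$$(q_1,q_2):P_\alpha z\to\mathbb P^1\times\mathbb P^1,\qquad z\mapsto(0,1).$$
The image is the complement of the diagonal. The function $f=q_2-q_1$ satisfies $f(by)=\alpha(b)f(y)$.

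On the smooth open subset $P_\alpha z\subset Y_c$, the polar divisor of $f$ is $q_1^{-1}(\infty)+q_2^{-1}(\infty)$. Each summand is a fibre of an equivariant map from a homogeneous space to $P_\alpha/B$. So each is reduced and is a single $B$-orbit. By Case 3 of Lemma 6, these are the orbits of the clans $(s_\alpha\lambda,\mu,S\setminus\{\alpha\})$ and $(\lambda,s_\alpha\mu,S\setminus\{\alpha\})$.

Now let $E$ be a prime divisor of the normalization lying over the complement of $P_\alpha z$. It is $P_\alpha$-stable. Each $q_i$ extends to the generic point of $E$ and restricts to an equivariant rational map $E\dashrightarrow\mathbb P^1$. This map is not identically $\infty$, because $P_\alpha$ does not fix $\infty$. So $f$ has no pole along $E$.

*Suppose $\alpha\ne\beta$.* Put $k=\langle\beta,\alpha^\vee\rangle$. One of $\lambda,\mu$ takes the value $1$ on both $\alpha$ and $\beta$, so $k\ge0$ by (R1). Let $f'$ be the function given by induction for $(c',s_\alpha\beta)$.

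Define a rational function $\varphi$ on $P_\alpha$ by $\varphi(b\dot s_\alpha b')=\beta(b)\,(s_\alpha\beta)(b')$. With standard normalizations in $SL_2$,
$$u_{-\alpha}(x)=u_\alpha(1/x)\,\alpha^\vee(1/x)\,\dot s_\alpha\,u_\alpha(1/x).$$
Hence $\varphi(u_{-\alpha}(x))=x^{-k}$, and the divisor of $\varphi$ is $-k[B]$.

The formula $f([g,y])=\varphi(g)f'(y)$ defines a rational function on $P_\alpha\times^BY_{c'}$ with the required equivariance. In a local trivialization over $\mathbb P^1$, it is a function of the base times a function of the fibre. So its polar cycle is $k$ times the fibre over the base point, plus $P_\alpha\times^B\operatorname{Pol}(f')$. Pushing forward by $\pi$ gives
$$\operatorname{Pol}(f)=k[Y_{c'}]+\partial_\alpha\operatorname{Pol}(f').$$
Lemma 6 completes the induction. ∎

## 6. Proof of Theorem 2

**Lemma 8.** Let $c$ be nonterminal and $\beta=\beta(c)$. Then $c^\sharp$ is a clan, and
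$$z(t):=(x_\lambda,\exp(e+te_\beta)x_\mu)\in Bz_{c^\sharp}\qquad\text{for all }t\ne0.$$

*Proof.* The root $\big(\prod_{\gamma\in S}s_\gamma\big)\beta$ has $\lambda$-value $1-p$, so $p\le2$. For $\gamma\in S_\beta$ we have $(\gamma,\beta)>0$ by (R1). So $\gamma-\beta$ is a root of type $(0,0)$, and it is positive because $\beta\in D(c)$.

Root subgroups of type $(0,0)$ fix $x_\lambda$ and $x_\mu$. It therefore suffices to conjugate $e+te_\beta$, by positive root subgroups of this type, to a vector with support $S^\sharp$.

If $S_\beta=\varnothing$, there is nothing to do. Otherwise choose a shortest $\gamma\in S_\beta$ and put $\varepsilon=\gamma-\beta$. Any $\gamma''\in S\setminus S_\beta$ is orthogonal to $\varepsilon$, and $\gamma''-\varepsilon\notin\Phi$ by (R2). Hence $\gamma''+\varepsilon\notin\Phi$, and $U_\varepsilon$ fixes $e_{\gamma''}$.

Suppose $\langle\beta,\gamma^\vee\rangle=2$. Then $S_\beta=\{\gamma\}$, and the $\varepsilon$-string through $\beta$ is $\beta,\gamma,2\gamma-\beta$. Its last root is $\beta'$, which is orthogonal to $\beta$. Completing the square in the nondegenerate binary form $te_\beta+e_\gamma$ gives support $\{\beta,\beta'\}$, as required.

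Suppose $\langle\beta,\gamma^\vee\rangle=1$. Then $(\gamma,\varepsilon)>0$, so $\gamma+\varepsilon\notin\Phi$. Choose $s\neq0$ with $u_\varepsilon(s)(te_\beta+e_\gamma)=te_\beta$. This finishes the case $S_\beta=\{\gamma\}$.

There remains the case $S_\beta=\{\gamma,\gamma'\}$, with $\langle\beta,\gamma^\vee\rangle=\langle\beta,\gamma'^\vee\rangle=1$. Both roots are at least as long as $\beta$. If both were longer, the orthogonal projection $(\gamma+\gamma')/2$ of $\beta$ would have the same length as $\beta$, and so would equal $\beta$. That is impossible, since $\gamma-\beta$ and $\gamma'-\beta$ are both positive. Thus $|\gamma|=|\beta|=|\varepsilon|$.

Put $m=\langle\gamma',\beta^\vee\rangle\in\{1,2\}$ and $\delta_j=\gamma'+j\varepsilon$. Then $u_\varepsilon(s)e_{\gamma'}$ has support $\{\delta_0,\dots,\delta_m\}$. The reflection $s_\varepsilon$ fixes $\gamma^\vee+\gamma'^\vee$ and sends $\gamma$ to $\beta$. Hence $\delta_m=s_\varepsilon\gamma'=\beta'$, and $S^\sharp=s_\varepsilon S$ is an orthogonal subset of $J$.

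We must still remove the terms $e_{\delta_j}$ with $j<m$. Since $\langle\delta_j,\beta^\vee\rangle=m-j>0$, the difference $\eta_j=\delta_j-\beta$ is a root. It is positive and has type $(0,0)$. By (R2) for $S^\sharp$, the group $U_{\eta_j}$ fixes the root vectors of $S^\sharp\setminus\{\beta\}$.

It also fixes $e_{\delta_i}$ for $i<m$. Indeed, $|\delta_i+\delta_j-\beta|^2$ equals $5|\beta|^2$ when $m=2$ and $i=j=0$, and equals $3|\beta|^2$ in the other cases. So $\delta_i+\eta_j$ is not a root. Thus $U_{\eta_j}$ only adds arbitrary multiples of $e_{\delta_j}$ to our vector, and we can remove that term. ∎

*Proof of Theorem 2.* We always have $Y_c\subset X_\lambda\times X'_\mu$. If $c$ is terminal, Lemma 4 gives equality.

Otherwise let $\beta=\beta(c)$, $N=\prod_{\delta\succ\beta}U_\delta$ and $N'=U_\beta N$. By Lemma 5, $Y_c$ is stable under $1\times N$. Put $Y(t)=(1,u_\beta(t))Y_c$, and let
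$$\Gamma=\overline{\bigcup_{t\in\mathbb C}\{t\}\times Y(t)}\ \subset\ \mathbb P^1\times X\times X'.$$
This is irreducible of dimension $\dim Y_c+1$. Its part over $\mathbb C$ is isomorphic to $\mathbb C\times Y_c$. Let $\pi:\Gamma\to X\times X'$ be the projection.

Conjugation by $B$ acts on $N'/N\cong\mathbb C$ through $\beta$, so $bY(t)=Y(\beta(b)t)$. Thus $B$ acts on $\Gamma$, scaling $t$ by $\beta$. The group $1\times N'$ also acts on $\Gamma$, translating $t$.

The point $z(t)$ of Lemma 8 lies in $Y(t)$, and $z(0)=z_c$. Therefore
$$Y_c\subset Y_{c^\sharp}\subset\pi(\Gamma).$$
The derivative of $z(t)$ at $0$ is $(0,e_\beta)$, which is not tangent to $Y_c$ by Lemma 4. So the first inclusion is strict. By dimension, $\pi(\Gamma)=Y_{c^\sharp}$, and the $B$-orbit of $(1,z(1))$ is dense in $\Gamma$.

Let $f$ be the function of Proposition 7 for $(c^\sharp,\beta)$, scaled so that $f(z(1))=1$. Then $f\circ\pi=t$ on that dense orbit. Hence $\Gamma$ is the closure of the graph of $f$, and $\pi$ is birational onto $Y_{c^\sharp}$. The fibres of $\Gamma$ over $0$ and $\infty$ therefore satisfy
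$$\pi_*[\Gamma_0]=[Y_c],\qquad \pi_*[\Gamma_\infty]=\operatorname{Pol}(f)=[Y_{\Pi(c^\sharp,\beta)}].$$
In $H_T^2(\mathbb P^1)$ we have $[0]-[\infty]=\beta$. Pulling this back to $\Gamma$ and pushing forward by $\pi$ gives the transition formula.

The connected group $1\times N'$ preserves $\pi(\Gamma)$ and every component of $\Gamma_\infty$. By Lemma 5, no clan on the right of the formula has a root $\succeq\beta$ in its diagram. So $\beta(c)$ strictly decreases along every path. Iterating the formula gives the expansion of $[Y_c]$. ∎

## 7. Proof of Theorem 1

We use standard facts about stable maps [FP, KP]. The space $\overline M_{0,3}(X,d)$ is an irreducible normal projective variety of dimension $\dim X+d\iota$. The maps $f:\mathbb P^1\to X$, marked at $0,1,\infty$, form a smooth dense open subset. Its tangent space at $f$ is $H^0(f^*T_X)$.

The map $\mathrm{ev}_3$ is $G$-equivariant, so it is a locally trivial fibration. Since $P$ is connected, the fibre $M=\mathrm{ev}_3^{-1}(x_{\lambda_0})$ is irreducible, of dimension $d\iota$. Put $\mathrm{ev}=(\mathrm{ev}_1,\mathrm{ev}_2)$.

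The vanishing and degree-one assertions in the next proposition belong to the "quantum equals classical" theory [BKT, CMP, BM]. We include a short proof.

**Proposition 9.** The cycle $\mathrm{ev}_*[M]$ is zero if $d>r$. If $d\le r$, it equals $[Y_c]$ for $c=(\lambda_d,\lambda_d,\{\theta_1,\dots,\theta_d\})$.

*Proof.* **Step 1: $d>r$.** We claim that $f^*T_X$ has a line bundle summand of degree at least $3$, for every $f:\mathbb P^1\to X$ of degree $d$.

Outside type A, the table gives $d\iota>2\dim X$, which proves the claim. For $Gr(k,n)$ with $k=r$, write $T_X=\mathcal S^*\otimes\mathcal Q$. The bundle $f^*\mathcal S^*$ has rank $k$ and degree $d>k$, so it has a summand of degree at least $2$. The bundle $f^*\mathcal Q$ has a summand of degree at least $1$. The claim follows.

Thus the kernel $H^0(f^*T_X(-3))$ of the differential of $\mathrm{ev}|_M$ is nonzero on a dense open set. So $\mathrm{ev}|_M$ is not generically finite, and $\mathrm{ev}_*[M]=0$.

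**Step 2: each $h_j=\theta_1^\vee+\dots+\theta_j^\vee$ is dominant.** On $R$ it is nonnegative by (R1) applied to $-\lambda_0$. Let $\alpha\notin R$ be simple, and suppose $\langle\alpha,\theta_i^\vee\rangle<0$. By (R2) this happens for at most one $i$. The pairing is $-1$ because $\theta_i$ is long.

By the choice of $\theta_i$, the root $\theta_i+\alpha\in R$ is not orthogonal to some $\theta_k$ with $k<i$. Then $\langle\alpha,\theta_k^\vee\rangle>0$ by (R1). Hence $h_j(\alpha)\ge0$ for all $j$.

**Step 3: the image, for $d\le r$.** Put $\lambda=\lambda_d=s_{\theta_1}\cdots s_{\theta_d}\lambda_0$, $h=h_d$ and $S=\{\theta_1,\dots,\theta_d\}$. The commuting root $SL_2$'s of the $\theta_i$ sweep out a copy of $(\mathbb P^1)^d$ through $x_\lambda$. Each factor is a line because $\theta_i$ is long.

The diagonal $f(t)=\exp(te)x_\lambda$ has degree $d$, and $f(\infty)=x_{\lambda_0}$. So $f\in M$ and $\mathrm{ev}(f)=z_c$. Hence $Y_c\subset\mathrm{ev}(M)$. Computing the degree of $T_X$ on each of the $d$ lines gives
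$$d\iota=\sum_{\delta\in\Phi,\ \lambda(\delta)=1}h(\delta).$$
In this sum $h(\delta)=1-\lambda_0(\delta)\in\{0,1,2\}$. We consider the nonzero terms.

* If $h(\delta)\ge1$, then $\delta$ is positive by Step 2. So $\delta\in J=I(\lambda)$.
* If $h(\delta)=2$, then moreover $\delta\notin D(c)$. This is clear if $\delta\in S$. Otherwise $\delta$ pairs to $1$ with exactly two coroots $\theta_i^\vee,\theta_j^\vee$, where $i<j\le d$. Then $\delta-\theta_j$ is a root with $h_i(\delta-\theta_j)=1$, so it is positive.

By Lemma 4,
$$\dim M=d\iota\le|J|+|J\setminus D(c)|=\dim Y_c.$$
Therefore $\mathrm{ev}:M\to Y_c$ is surjective and generically finite.

**Step 4: the degree is one.** Since $Bz_c$ is open in $Y_c$, the fibre over $z_c$ is finite and consists of maps with domain $\mathbb P^1$. The torus $T_S=(\bigcap_{i\le d}\ker\theta_i)^\circ$ acts on this finite fibre, so it acts trivially. A $\mathbb P^1$ with three marked points has no automorphisms. Hence every map in the fibre lands in the component of $X^{T_S}$ through $x_\lambda$. That component is the orbit of $x_\lambda$ under the centralizer of $T_S$.

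Suppose $\Phi$ is simply laced. A root in the span of $S$, other than the $\pm\theta_i$, would be half a signed sum of four of the $\theta_i$. Applying the reflections $s_{\theta_i}$ would give a root with $\lambda$-value $2$, which is impossible. So the centralizer has roots $\pm S$, and the component is $(\mathbb P^1)^d$.

Each coordinate of a map in the fibre fixes $0,1,\infty$, and the $d$ degrees sum to $d$. So every coordinate is the identity, and the fibre is $\{f\}$.

In types C and B, use the embeddings $LG(n,2n)\subset Gr(n,2n)$ and $Q^{2n-1}\subset Q^{2n}$. They preserve degrees, the point $x_{\lambda_0}$, and the root subgroups of the $\theta_i$. Uniqueness of $f$ thus follows from the simply laced case. ∎

*Proof of Theorem 1.* Put $M_\nu=\mathrm{ev}_3^{-1}(X_\nu)$. If $\alpha$ is simple and $\nu(\alpha)=-1$, then $P_\alpha\times^BX_\nu\to X_{s_\alpha\nu}$ is birational. So is its base change $P_\alpha\times^BM_\nu\to M_{s_\alpha\nu}$. With the notation of §2.3, it follows that
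$$\mathrm{ev}_*[M_\nu]=\partial_{\alpha_1}\cdots\partial_{\alpha_l}\,\mathrm{ev}_*[M].$$
By Proposition 9 and Lemma 6, this is $[Y_{c(\nu,d)}]$ for $d\le r$, and zero for $d>r$.

By the projection formula, $N_{\lambda\mu}^{\nu,d}$ is the coefficient of $[X_\lambda\times X_\mu]$ in $\mathrm{ev}_*[M_\nu]$. Theorem 2 identifies that coefficient with the stated path sum. The assertions on lengths and weights hold because $\beta(c)$ strictly decreases along paths. ∎

*Proof of Corollary 3.* (a) Clans have size polynomial in the rank, and the operations of §2 take polynomial time. An edge of weight $1$ is specified by a term of $\Pi$ and a positive integer at most its coefficient. This needs polynomially many bits, as does the multiplicity of the starting clan. Paths have at most $|\Phi^+|$ edges.

Write each root weight as a sum of simple roots, with repetitions, and choose one summand on each such edge. The desired coefficient counts the decorated paths that produce the given monomial. These can be recognized in polynomial time.

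(b) The variety $G/(P\cap Q)$ is the $G$-orbit of $(x_{\lambda_0},x_{\mu_0})$ in $X\times X'$. Its Schubert variety indexed by $w$ is $Y_{(w\lambda_0,w\mu_0,\varnothing)}$. Apply Theorem 2. ∎
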